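\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[hidelinks]{hyperref}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{obs}[theorem]{Observation}
\setlist{itemsep=1pt,topsep=3pt}

\title{\textbf{Planar Graphs have Queue-Number at most 10}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every planar graph has queue-number at most $10$, and that every bipartite planar graph has queue-number at most $5$. The best previous bounds were $33$ and $22$. In place of product structure, the proof uses a recursive partition into pieces called combs. A comb may have many vertices in one layer, but planarity orders them consistently with the neighbouring combs. We also show that graphs of Euler genus $g\geq1$ have queue-number $O(\sqrt g)$. This is best possible, and answers a question of Dujmovi\'c, Joret, Micek, Morin, Ueckerdt and Wood. Finally, combs reduce the upper bound on the track-number of planar graphs from $225$ to $108$.
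\end{abstract}

\section{Introduction}

How many queues does it take to lay out a planar graph? Given a linear ordering $\preceq$ of the vertices of a graph $G$, two edges $vw$ and $xy$ \emph{nest} if $v\prec x\prec y\prec w$. A \emph{queue} is a set of edges no two of which nest. A \emph{$k$-queue layout} is a vertex ordering together with a partition of $E(G)$ into $k$ queues, and the \emph{queue-number} of $G$ is the least $k$ for which such a layout exists.

Heath, Leighton and Rosenberg~\cite{HLR92} conjectured in 1992 that a constant number of queues suffices for all planar graphs. Dujmovi\'c, Joret, Micek, Morin, Ueckerdt and Wood~\cite{DJMMUW20} proved this with the constant $49$. They partition a planar graph into tripods, each having at most three vertices in each layer of a BFS layering, so that the quotient has treewidth at most $3$. A layout of the quotient is then blown up into a layout of the graph.

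Later improvements refine this scheme. Bekos, Gronemann and Raftopoulou~\cite{BGR23} gave the bound $42$ by reordering the legs of the tripods. Pupyrev found a gap in their argument~\cite{Pup26a}, and then used a different reordering to prove the bound $33$~\cite{Pup26b}. For bipartite planar graphs, F\"orster, Kaufmann, Merker, Pupyrev and Raftopoulou~\cite{FKMPR23} gave the bound $28$, which Pupyrev~\cite{Pup26b} lowered to $22$. The best known lower bounds are $4$ for planar graphs~\cite{ABGKP20} and $3$ for bipartite planar graphs~\cite{FKMPR23}.

\subsection{Main Results}

We close most of the gap between these upper and lower bounds.

\begin{theorem}\label{Planar}
Every planar graph has queue-number at most $10$.
\end{theorem}

\begin{theorem}\label{Bipartite}
Every bipartite planar graph has queue-number at most $5$.
\end{theorem}

We do not determine the exact maximum in either case.

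Dujmovi\'c et al.~\cite{DJMMUW20} also proved that graphs of Euler genus $g$ have queue-number at most $4g+49$, and asked whether $o(g)$ is possible. Here we obtain the exact order of growth.

\begin{theorem}\label{Genus}
Every graph of Euler genus $g$ has queue-number at most $554\sqrt g+10$.
\end{theorem}

The complete graph $K_n$ has Euler genus $O(n^2)$ and queue-number $\lfloor n/2\rfloor$~\cite{HR92}. So Theorem~\ref{Genus} is tight up to the constant factor, which we have not optimised.

Our last result concerns track layouts, which are defined in Section~\ref{SecTrack}. The best previous bound was $225$, due to Pupyrev~\cite{Pup20}.

\begin{theorem}\label{Track}
Every planar graph has track-number at most $108$.
\end{theorem}

As in~\cite{DJMMUW20}, we list the vertices layer by layer. The difference lies in the partition. Its parts, the \emph{combs}, can be arbitrarily wide, but each has a crossing-free drawing on the layers; they are weakly levelled planar in the sense of~\cite{BDDEW19}. Where two combs run alongside each other, their orderings agree. The edges then fall into four types, needing $2$, $2$, $4$ and $2$ queues. The combs themselves are arranged breadth-first, an idea taken from the layouts of graphs of bounded treewidth in~\cite{DMW05,Wie17,ABGKP20}.

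\subsection{Outline}

Section~\ref{SecTools} introduces frames, which are the objects of our recursion. Section~\ref{SecCombs} shows how to extract a comb from a frame and how to order it. Theorems~\ref{Planar} and~\ref{Bipartite} are proved in Section~\ref{SecPlanar}, Theorem~\ref{Genus} in Section~\ref{SecGenus}, and Theorem~\ref{Track} in Section~\ref{SecTrack}. Section~\ref{SecOpen} lists open problems.

\section{Tools}\label{SecTools}

\subsection{Layerings}

A \emph{layering} of a graph $G$ is a partition $(V_0,V_1,\dots)$ of $V(G)$ in which the ends of each edge lie in one layer (an \emph{intra-layer} edge) or in two consecutive layers (an \emph{inter-layer} edge). Write $d(v)=i$ for $v\in V_i$. In a \emph{BFS layering}, $d(v)$ is the distance from $v$ to a chosen root of its component. A path is \emph{descending} if $d$ increases by $1$ at each step, and \emph{ascending} if $d$ decreases by $1$ at each step. A single vertex is both. A vertex ordering is \emph{layered} if it lists $V_0$, then $V_1$, and so on.

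Fix a layered ordering. A set of oriented edges is \emph{monotone} if:
\begin{itemize}
\item $d(v)-d(u)$ is the same for all its edges $uv$, and if this value is $0$ then $u\prec v$ for all of them;
\item whenever $uv$ and $u'v'$ are in the set, with $d(u)=d(u')$ and $u\prec u'$, we have $v\preceq v'$.
\end{itemize}

\begin{obs}\label{MonotoneQueue}
Every monotone set is a queue.
\end{obs}

\begin{proof}
By the first condition, two nested edges of the set would have their tails in a common layer and their heads in a common layer, with the tails and the heads in opposite orders. The second condition forbids this.
\end{proof}

\subsection{Frames}

Fix a simple graph $G$ with a layering, and a non-empty set $K\subseteq V(G)$. A \emph{frame} for $K$ is a loopless plane multigraph $J$ whose vertices are those of $K$ and two new vertices, the \emph{source} $s$ and the \emph{sink} $t$, such that:
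\begin{enumerate}[label=(F\arabic*)]
\item $J-\{s,t\}=G[K]$;
\item exactly two edges $e_L$ and $e_R$ join $s$ and $t$, and they bound the outer face;
\item from each vertex of $K$ there is an ascending path in $G[K]$ to a neighbour of $s$;
\item $J-s$ is connected.
\end{enumerate}
The source and sink belong to no layer. The \emph{sink order} of $J$ is the rotation of the edges at $t$, read from $e_L$ through the interior to $e_R$.

Let $\Delta$ be the closed disc bounded by $e_L\cup e_R$. Given an $st$-path $P$ in $J$, a point of $\Delta\setminus P$ is \emph{left} of $P$ if $P\neq e_L$ and the point lies in the closed disc bounded by $e_L\cup P$. Otherwise it is \emph{right} of $P$. Left and right are thus fixed by the names $e_L$ and $e_R$, not by an orientation of the plane.

A \emph{bond} of $J$ is a partition $(A,B)$ of $V(J)$ such that $s\in A$, $t\in B$, and both $J[A]$ and $J[B]$ are connected. Its \emph{cut edges} are the edges between $A$ and $B$. By planar duality, they correspond to a cycle of the dual graph. So there is a simple arc in $\Delta$ that starts on $e_L$, ends on $e_R$, crosses every other cut edge once, and meets $J$ nowhere else. This arc divides $\Delta$ into two discs, one containing $A$ and the other $B$. The order in which it meets the cut edges is the \emph{cut order}. We use three standard consequences.
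\begin{enumerate}[label=(B\arabic*)]
\item If either $A$ or $B$ is contracted to a vertex, and loops are deleted, then the rotation at that vertex, read from $e_L$ to $e_R$, is the cut order.
\item Let $e_1,e_2,e_3,e_4$ be distinct cut edges in this order. Every path in $J[B]$ joining the $B$-ends of $e_1$ and $e_3$ meets every path in $J[B]$ joining the $B$-ends of $e_2$ and $e_4$.
\item Let $P\neq e_L,e_R$ be an $st$-path whose only vertex in $A$ is $s$. The cut edges left of $P$ precede the first edge of $P$, and the cut edges right of $P$ follow it.
\end{enumerate}
Statement (B2) is the Jordan curve theorem in the disc containing $B$. Statement (B3) holds because the arc crosses $P$ exactly once.

\subsection{Sweeping}

The next lemma is a well-known property of planar $st$-graphs; see for example~\cite{TT86}. We include its short proof.

\begin{lemma}\label{Sweep}
Let $Q$ be a subgraph of a frame that contains $e_L$ and $e_R$. Suppose that $Q$ is oriented acyclically, so that each vertex other than $s$ has an incoming edge and each vertex other than $t$ has an outgoing edge. Then there are directed $st$-paths $e_L=P_0,P_1,\dots,P_m=e_R$ in $Q$, and a numbering $f_1,\dots,f_m$ of the inner faces of $Q$, such that for each $k\geq1$ the path $P_k$ arises from $P_{k-1}$ by replacing a subpath with a path to its right, and these two subpaths together bound $f_k$.
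\end{lemma}

\begin{proof}
Suppose that $P=P_{k-1}\neq e_R$ has been found. A \emph{detour} is a directed path with at least one edge that has both ends on $P$ and otherwise lies right of $P$. For instance, $e_R$ is a detour. Each detour encloses a region together with a subpath of $P$. Choose a detour $R$ whose region is minimal.

Suppose that some edge of $Q$ lies inside this region. Extend it backwards and forwards until it reaches the boundary of the region. If the start is an internal vertex of $R$, continue backwards along $R$; if the end is an internal vertex of $R$, continue forwards along $R$. Since $Q$ is acyclic, the result is a detour, and it encloses a smaller region. This is a contradiction.

So the region is a face $f_k$. By acyclicity, the start of $R$ precedes its end on $P$. Obtain $P_k$ by rerouting $P$ along $R$. Each step moves one face from the right of the path to its left, so the process reaches $e_R$ after using every inner face once.
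\end{proof}

Every vertex and every edge of $Q$ lies on some $P_k$. A vertex that leaves the path lies left of all later paths. So the indices of the paths containing a given vertex form an interval.

\section{Combs}\label{SecCombs}

Throughout this section, $J$ is a frame for $K$. Partition $K$ as follows.
\begin{itemize}
\item The \emph{comb} $Z$ of $J$ is the set of vertices from which there is a descending path in $G[K]$ to a neighbour of $t$.
\item $X$ is the set of vertices of $K\setminus Z$ from which there is an ascending path in $G[K\setminus Z]$ to a neighbour of $s$.
\item $C_1,\dots,C_n$ are the vertex sets of the components of $G[K\setminus(Z\cup X)]$.
\end{itemize}

\subsection{Splitting a Frame}

\begin{lemma}\label{Basic}
The following hold.
\begin{enumerate}[label=(\alph*)]
\item $Z$ is non-empty and contains every neighbour of $t$ in $K$. No vertex of any $C_j$ is adjacent to $s$.
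\item If $uv$ is an edge with $u\in Z$ and $v\in K\setminus Z$, then $d(v)-d(u)\in\{0,1\}$. If $uv$ is an edge with $u\in X$ and $v\in C_j$, then $d(v)-d(u)\in\{-1,0\}$.
\item From each vertex of $Z$ there is a descending path in $G[Z]$ to a neighbour of $t$, and an ascending path in $G[Z]$ to a neighbour of $s$.
\item From each vertex of $X$ there is an ascending path in $G[X]$ to a neighbour of $s$.
\item From each vertex of $C_j$ there is an ascending path in $G[C_j]$ to a vertex with a neighbour in $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from (F4) and the definitions. An ascending step in $G[K]$ from a vertex of $Z$ stays in $Z$. A descending step in $G[K\setminus Z]$ from a vertex of $X$ stays in $X$. These two facts give (b), and the first of them together with (F3) gives the ascending path in (c). A path witnessing that a vertex is in $Z$ lies in $Z$, and likewise for $X$. This gives the rest of (c), and (d).

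For (e), take the ascending path from $v\in C_j$ given by (F3). By (a), it leaves $C_j$. Its first vertex outside $C_j$ is in $Z\cup X$, and by (b) that vertex is not in $X$.
\end{proof}

By Lemma~\ref{Basic}, the set $\{t\}\cup Z$ induces a connected subgraph of $J$, and
\[
A:=\{s\}\cup X,\qquad B:=\{t\}\cup Z\cup C_1\cup\dots\cup C_n
\]
form a bond. From now on, \emph{the cut order of $J$} means the cut order of this bond.

We now define frames for $X$ and for each $C_j$. In both constructions, after contracting, we delete all loops and all edges between the source and the sink other than $e_L$ and $e_R$.

\smallskip\noindent\textbf{The successor.} If $X\neq\emptyset$, then let $J^+$ be obtained from $J$ by contracting $B$ into the sink. The source is still $s$. Lemma~\ref{Basic}(d) gives (F3), and (F4) is inherited from $J$. So $J^+$ is a frame for $X$, called the \emph{successor} of $J$.

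\smallskip\noindent\textbf{The children.} For each $j$, let $J_j$ be obtained from $J$ by deleting all the sets $C_{j'}$ with $j'\neq j$, contracting $\{t\}\cup Z$ into the new \emph{source}, and contracting $A$ into the new \emph{sink}. Note that the two sides exchange roles, while $e_L$ and $e_R$ keep their names. If the new sink has no neighbour in $C_j$, then it has degree $2$ and its inner face is incident with a vertex of $C_j$. In this case, join the sink to one such vertex. Now (F4) holds because $G[C_j]$ is connected, and Lemma~\ref{Basic}(e) gives (F3). So $J_j$ is a frame for $C_j$, called a \emph{child} of $J$.

\smallskip
The point of these definitions is the following consequence of (B1).

\begin{obs}\label{Inherit}
Every edge of $G$ from $X$ to $K\setminus X$ becomes an edge at the sink of $J^+$. Every edge of $G$ from $X$ to $C_j$ becomes an edge at the sink of $J_j$. In both cases, the sink order of these edges is the cut order of $J$.
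\end{obs}

\subsection{Ordering a Comb}

The next lemma contains the remaining topology needed for Theorem~\ref{Planar}.

\begin{lemma}\label{Order}
The sets $Z\cap V_i$ can be linearly ordered, and $C_1,\dots,C_n$ can be numbered, so that for all $i$ and all $z\prec z'$ in $Z\cap V_i$:
\begin{enumerate}[label=(O\arabic*)]
\item if $zz'$ is an edge, then $z$ and $z'$ are consecutive in $Z\cap V_i$;
\item if $zw$ and $z'w'$ are edges with $w,w'\in Z\cap V_{i+1}$, then $w\preceq w'$;
\item in the sink order, every edge $zt$ precedes every edge $z't$;
\item if $z$ and $z'$ are not consecutive in $Z\cap V_i$, and they have neighbours in $C_j$ and $C_{j'}$ respectively, then $j<j'$;
\item in the cut order, every edge from $X$ to $z$ precedes every edge from $X$ to $z'$.
\end{enumerate}
Moreover,
\begin{enumerate}[label=(O\arabic*),start=6]
\item if $j<j'$, then in the cut order every edge from $X$ to $C_j$ precedes every edge from $X$ to $C_{j'}$.
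\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q$ be the subgraph of $J[Z\cup\{s,t\}]$ obtained by deleting the intra-layer edges. Orient its edges out of $s$, into $t$, and from each layer to the next. This orientation is acyclic, and by Lemma~\ref{Basic}(c) it satisfies the hypothesis of Lemma~\ref{Sweep}. Let $P_0,\dots,P_m$ and $f_1,\dots,f_m$ be given by that lemma.

The internal vertices of $P_k$ form a descending path, so $P_k$ has at most one vertex in each layer. Hence the intervals $\{k:z\in P_k\}$, for $z\in Z\cap V_i$, are pairwise disjoint. Order $Z\cap V_i$ according to these intervals. Thus for distinct $z,z'\in Z\cap V_i$ with $z\in P_k$ and $z'\in P_{k'}$, we have $z\prec z'$ if and only if $k<k'$.

\smallskip\noindent\textbf{Proof of (O1)--(O3).}
An intra-layer edge $zz'$ is drawn in some face $f_k$, so its ends lie on $P_{k-1}\cup P_k$. Thus $z\in P_{k-1}$ and $z'\in P_k$, which gives (O1). For (O2), say $zw$ lies on $P_k$ and $z'w'$ lies on $P_{k'}$. Then $k<k'$, so $w\preceq w'$. Similarly, if $zt$ lies on $P_k$ and $z't$ lies on $P_{k'}$, then $k<k'$. No point of $P_{k'}$ is left of $P_k$, which gives (O3).

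\smallskip\noindent\textbf{Proof of (O5).}
Say $z\in P_k$ and $z'\in P_{k'}$, so $k<k'$. Let $e$ be the first edge of $P_k$, and let $a$ and $a'$ be edges from $X$ to $z$ and to $z'$ respectively. The vertex $z'$ is right of $P_k$, and hence so is $a'$. By (B3), $e$ precedes $a'$.

Suppose that $a'$ precedes $a$. Then $e,a',a,e_R$ occur in this order. The subpath of $P_k$ from its second vertex to $z$ joins the $B$-ends of $e$ and $a$. The subpath of $P_{k'}$ from $z'$ to $t$ joins the $B$-ends of $a'$ and $e_R$. The first subpath lies in $V_0\cup\dots\cup V_i$, the second lies in $\{t\}\cup V_i\cup V_{i+1}\cup\cdots$, and they use different vertices of $V_i$. So they are disjoint, contrary to (B2).

\smallskip\noindent\textbf{Proof of (O6).}
Let $C$ and $C'$ be two of the sets $C_1,\dots,C_n$. There are no cut edges $e_1,e_2,e_3$, in this order, with $e_1$ and $e_3$ incident with $C$ and with $e_2$ incident with $C'$. Indeed, $C$ and $C'\cup Z\cup\{t\}$ are disjoint connected subsets of $B$, so this would contradict (B2) with $e_4=e_R$. Hence the cut edges at one of $C,C'$ all precede the cut edges at the other.

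Each such set $C$ is connected and avoids $Q$, so it lies in a single face $f_{k(C)}$. Number the sets by non-decreasing $k(C)$. Break ties by the order of their cut edges, putting the sets without cut edges last. If $k(C)<k(C')$, then the edges at $C$ are left of $P_{k(C)}$ and the edges at $C'$ are right of it. So (B3) gives (O6) in this case, and the tie-breaking rule gives it otherwise.

\smallskip\noindent\textbf{Proof of (O4).}
Let $k:=k(C_j)$ and $k':=k(C_{j'})$. Then $z\in P_{k-1}\cup P_k$ and $z'\in P_{k'-1}\cup P_{k'}$. Some vertex of $Z\cap V_i$ lies strictly between $z$ and $z'$; say it is on $P_h$. Then $k-1<h<k'$. Hence $k<k'$, and so $j<j'$.
\end{proof}

\section{Proof of Theorems~\ref{Planar} and~\ref{Bipartite}: Planar Graphs}\label{SecPlanar}

We prove a stronger statement, which is also needed for surfaces.

\begin{theorem}\label{Layered}
Let $G$ be a plane graph with a layering in which every vertex not on the outer face has a neighbour in the previous layer. Then $G$ has a layered ordering for which the intra-layer edges can be partitioned into five queues, and the inter-layer edges can be partitioned into five queues.
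\end{theorem}

\begin{proof}[Proof of Theorems~\ref{Planar} and~\ref{Bipartite} assuming Theorem~\ref{Layered}]
Draw the components of $G$ side by side, and take a BFS layering whose roots are on the outer face. Theorem~\ref{Layered} gives a $10$-queue layout. If $G$ is bipartite, then there are no intra-layer edges.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Layered}]
We build the combs, order the vertices, and then assign the edges to queues.

\smallskip\noindent\textbf{The combs.}
Consider a component of $G$ on its own, with vertex set $K$. Add a vertex $s$ adjacent to all the vertices on its outer face. In a face incident with $s$, add a vertex $t$ and two $st$-edges bounding an empty digon, and make this digon the outer face. Join $t$ to a vertex of $K$ on its other face. By hypothesis, an ascending path can be extended until it reaches a neighbour of $s$. So this is a frame for $K$, which we call \emph{initial}.

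Starting from the initial frames, repeatedly form successors and children. Since combs are non-empty, this process terminates, and the combs of all the frames obtained partition $V(G)$. Apply Lemma~\ref{Order} to each frame.

A \emph{chain} is a maximal sequence of frames, each the successor of the one before. The \emph{index} of a frame is its position in its chain, counted from $0$. A chain starts either with an initial frame, or with a child $J_j$ of some frame $J$. In the first case its frames have \emph{generation} $0$. In the second case $J$ is the \emph{parent} of the chain, and the frames of the chain have generation one more than that of $J$.

\smallskip\noindent\textbf{The ordering.}
Order the frames by generation. Within a generation, keep each chain together and order it by index. The chains of generation $0$ are ordered arbitrarily. The chains of any later generation are ordered according to their parents, and those with a common parent $J$ are ordered as $J_1,\dots,J_n$. This ordering has the following property.
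\begin{itemize}
\item[($*$)] Suppose that $J$ precedes $J'$. Then the successor of $J$ precedes the successor of $J'$, if both exist. Also, each chain with parent $J$ precedes each chain with parent $J'$.
\end{itemize}
Order $V(G)$ first by layer, then by the frame whose comb contains the vertex, and finally as in Lemma~\ref{Order}. Call a vertex $v$ \emph{odd} or \emph{even} according to its position in $Z\cap V_{d(v)}$, where $Z$ is its comb.

\smallskip\noindent\textbf{The types of edges.}
Consider an edge of $G$. The frames containing both its ends are linearly ordered by the recursion. Let $J$ be the last of them, and say that the edge \emph{belongs to} $J$. With the notation of Section~\ref{SecCombs}, the edge does not lie within $X$ or within any $C_j$, and it does not join two different sets $C_j$. So it can be oriented as $uv$ in one of the following ways.
\[
\begin{array}{c|l|l|c}
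\text{type}&\text{tail }u&\text{head }v&d(v)-d(u)\\\hline
\mathrm A&\text{in }Z&\text{in }Z,\text{ with }u\prec v&0\text{ or }1\\
\mathrm B&\text{in }Z&\text{in }X&0\text{ or }1\\
\mathrm C&\text{in }Z&\text{in some }C_j&0\text{ or }1\\
\mathrm D&\text{in }X&\text{in some }C_j&0\text{ or }{-1}
\end{array}
\]
The last column comes from Lemma~\ref{Basic}(b).

Next we locate the ends of these edges. By Lemma~\ref{Basic}(a) and Observation~\ref{Inherit}, the head of a type B edge and the tail of a type D edge lie in the comb of $J^+$. For the same reason, the head of a type D edge lies in the comb of $J_j$. The head of a type C edge is adjacent to the source of $J_j$. By Lemma~\ref{Basic}(a), a neighbour of the source of a frame is either in its comb, or is a neighbour of the source of its successor. So this head lies in the comb of some frame in the chain starting at $J_j$. In particular, $u\prec v$ for every intra-layer edge $uv$.

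Divide the edges into \emph{classes} according to their type, the value of $d(v)-d(u)$, and, for type C only, whether the tail is odd or even. There are $2+2+4+2=10$ classes. Five consist of intra-layer edges and five of inter-layer edges. By Observation~\ref{MonotoneQueue}, it remains to show that each class is monotone.

\smallskip\noindent\textbf{Each class is monotone.}
Let $uv$ and $u'v'$ be in the same class, with $d(u)=d(u')$ and $u\prec u'$. Then $d(v)=d(v')$, and we must show that $v\preceq v'$. Say the two edges belong to $J$ and $J'$ respectively.

Suppose first that $J\neq J'$. The tails lie in the combs of $J$ and $J'$ or, for type D, in the combs of their successors. In either case $J$ precedes $J'$, by ($*$). The heads lie in the combs of $J$ and $J'$ (type A), in the combs of their successors (type B), or in combs of chains with parents $J$ and $J'$ (types C and D). So $v\prec v'$, again by ($*$).

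Now suppose that $J=J'$.

\emph{Type A.} For inter-layer edges, apply (O2). For intra-layer edges, $v$ immediately follows $u$ by (O1), so $v\preceq u'\prec v'$.

\emph{Type B.} By (O5), $uv$ precedes $u'v'$ in the cut order of $J$, and hence in the sink order of $J^+$. So (O3), applied to $J^+$, rules out $v'\prec v$.

\emph{Type C.} Say $v\in C_j$ and $v'\in C_{j'}$. The tails have the same parity, so they are not consecutive. By (O4) we have $j<j'$, and thus $v\prec v'$.

\emph{Type D.} Say $v\in C_j$ and $v'\in C_{j'}$. By (O3) applied to $J^+$, the edge $uv$ precedes $u'v'$ in the sink order of $J^+$, and hence in the cut order of $J$. By (O6) we have $j\leq j'$. If $j<j'$ then $v\prec v'$. If $j=j'$ then $uv$ precedes $u'v'$ in the sink order of $J_j$, and (O3), applied to $J_j$, rules out $v'\prec v$.
\end{proof}

\section{Proof of Theorem~\ref{Genus}: Bounded-Genus Graphs}\label{SecGenus}

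The plan is to cut the surface into $O(g)$ discs along $O(g)$ paths of a BFS tree, lay out each disc by Theorem~\ref{Layered}, and put the discs and paths in random order. Cutting along a BFS tree by means of the dual graph is also the starting point in~\cite{DJMMUW20}. Kr\'al', Pek\'arkov\'a and \v{S}torgel~\cite{KPS24} used a related decomposition to bound twin-width by $O(\sqrt g)$. The random ordering goes back to the $O(\sqrt m)$ bound on the queue-number of graphs with $m$ edges~\cite{HLR92,DW04}.

In a rooted tree, we count each vertex among its own ancestors.

\begin{lemma}\label{Discs}
Let $G$ be a loopless multigraph that triangulates a surface of Euler genus $g\geq1$, and let $T$ be a spanning tree of $G$ with root $r$. Then there is a set $M$ of at most $6g$ vertices, and a subgraph $Y$ of $G$ whose vertices are the ancestors of the vertices in $M$, such that:
\begin{enumerate}[label=(\alph*)]
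\item $Y$ has at most $8g$ faces, each of which is an open disc;
\item for each face $F$ of $Y$ there is a set $M_F\subseteq M$ of size at most $4$, such that every vertex on the boundary of $F$ is an ancestor of a vertex in $M_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D$ be the spanning subgraph of the dual of $G$ formed by the duals of the edges not in $T$. Removing a tree does not disconnect a surface, so $D$ is connected. It has maximum degree at most $3$, and Euler's formula gives $|E(D)|-|V(D)|=g-1$.

Repeatedly delete vertices of degree $1$ from $D$, to obtain $D'$. Then $D'$ has minimum degree at least $2$ and $|E(D')|-|V(D')|=g-1$. So $D'$ has exactly $2g-2$ vertices of degree $3$. If $g\geq2$, let $S$ be the set of these vertices. If $g=1$, then $D'$ is a cycle; let $S$ consist of one of its vertices. In both cases $|S|\leq2g$, and every component of $D-S$ is a tree joined to $S$ by one or two edges. In particular, $D-S$ has at most $3|S|$ components.

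Let $M$ be the set of vertices of the triangles in $S$. Let $Y'$ consist of $T$ and the edges of these triangles. The faces of $Y'$ are the triangles in $S$, together with one face for each component of $D-S$. A face of the second kind consists of triangles glued along edges in the pattern of a tree, so it is an open disc. Let $Y$ be the subgraph of $Y'$ induced by the ancestors of the vertices in $M$. It arises from $Y'$ by repeatedly deleting vertices of degree $1$. This changes neither the number of faces nor the fact that they are discs, which proves (a).

If $F\in S$, let $M_F$ be its set of vertices. Otherwise, the boundary walk of $F$ uses one or two edges outside $T$; let $M_F$ be the set of their ends. The rest of the boundary walk consists of walks in $T$ between vertices of $M_F$. A boundary walk turns back along the same edge only at a vertex of degree $1$, and the only possible such vertex in $Y$ is $r$. So each of these walks in $T$ is either a path, or two paths meeting at $r$. In both cases it visits only ancestors of its ends. This proves (b).
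\end{proof}

A \emph{rainbow} is a set of pairwise nested edges. For a fixed vertex ordering, a set of edges can be partitioned into $k$ queues if and only if it contains no rainbow of size $k+1$~\cite{HR92}.

\begin{proof}[Proof of Theorem~\ref{Genus}]
By Theorem~\ref{Planar}, and by treating components separately, we may assume that $G$ is connected and $g\geq1$. Take a cellular embedding of $G$ in a surface of Euler genus $g$; see~\cite{MT01}. In each face, insert a vertex joined to all the corners of that face. It suffices to lay out the resulting triangulation, which we still call $G$. Parallel edges have no effect on queue layouts. Let $T$ be a BFS spanning tree of $G$ with layering $(V_0,V_1,\dots)$, and apply Lemma~\ref{Discs}.

\smallskip\noindent\textbf{The parts.}
Go through $M$, and for each $w\in M$ take those ancestors of $w$ that have not yet been taken. This partitions $V(Y)$ into at most $6g$ descending paths, the \emph{path parts}. For each face $F$ of $Y$, the vertices inside $F$ form a \emph{disc part}, which may be empty and which we also denote by $F$.

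For $i\geq0$, define a graph $H_i$ whose vertices are the parts. For each face $F$, put in $H_i$ a clique consisting of $F$ and those path parts that contain an ancestor of a vertex of $M_F$ in $V_i\cup V_{i+1}$. This clique has at most $9$ vertices, so $H_i$ has at most $m:=36\cdot8g=288g$ edges. Every edge of $G$ lies in the closure of a face of $Y$. Hence, if an edge of $G[V_i\cup V_{i+1}]$ joins two different parts, then these parts are adjacent in $H_i$.

For $w\in M$, let $\pi_w(i)$ be the path part containing the ancestor of $w$ in $V_i$, with a dummy value if $i>d(w)$. If $\pi_w(i)\neq\pi_w(i+1)$, then $i=d(w)$ or some path part starts in $V_{i+1}$. So there are at most $12g$ values of $i$ at which any $\pi_w$ changes. Since $H_i$ is determined by the values $\pi_w(i)$ and $\pi_w(i+1)$, there are at most $24g+1$ distinct graphs $H_i$.

\smallskip\noindent\textbf{Ordering the parts.}
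Order the parts uniformly at random, and let $q:=\lceil e\sqrt m\,\rceil\geq46\sqrt g$. A given matching of size $q$ is a rainbow with probability $2^qq!/(2q)!$. So a given $H_i$ has a rainbow of size $q$ with probability at most
\[
\binom mq\frac{2^qq!}{(2q)!}\leq\frac{(2m)^q}{(2q)!}\leq\Big(\frac{e^2m}{2q^2}\Big)^q\leq2^{-q}.
\]
Since $2^q>q^2>24g+1$, there is an ordering of the parts in which no $H_i$ has a rainbow of size $q$. Fix such an ordering.

\smallskip\noindent\textbf{Edges within parts.}
A disc part $F$ induces a plane graph, drawn in an open disc. If a vertex of this graph has no neighbour in it in the previous layer, then its parent in $T$ is on the boundary of $F$, so the vertex is on the outer face. Thus Theorem~\ref{Layered} applies. Order $V(G)$ first by layer, then by part, and within each disc part as in Theorem~\ref{Layered}.

The parts appear in the same order in every layer. So two intra-layer edges lying within different parts do not nest, and neither do two such inter-layer edges. Hence all the disc parts can share the same ten queues. The edges of the path parts can be added to one of the inter-layer queues.

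\smallskip\noindent\textbf{Edges between parts.}
Write each remaining edge as $uv$ with $u\prec v$. Divide these edges into three sets: the intra-layer edges, the inter-layer edges for which the part of $u$ precedes the part of $v$, and the other inter-layer edges.

Consider a rainbow $u_1v_1,\dots,u_pv_p$ in one of these sets, where $u_1\prec\dots\prec u_p\prec v_p\prec\dots\prec v_1$. All the $u_j$ lie in one layer $V_i$, and all the $v_j$ lie in one layer, namely $V_i$ or $V_{i+1}$. Let $a_j$ and $b_j$ be the parts containing $u_j$ and $v_j$. Then $a_1\preceq\dots\preceq a_p$ and $b_p\preceq\dots\preceq b_1$. Also $a_p\prec b_p$ for the first two sets, and $b_1\prec a_1$ for the third. So no part occurs both as some $a_j$ and as some $b_{j'}$.

A path part has at most one vertex in each layer, so it meets at most one edge of the rainbow. A disc part $F$ meets at most four, since the other ends of these edges are distinct ancestors of vertices of $M_F$ in a single layer. No edge joins two disc parts. Discard all but one of the rainbow edges at each disc part. At least $p/4$ edges remain, and their ends lie in pairwise distinct parts. They yield a rainbow in $H_i$. Hence $p\leq4(q-1)$.

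Altogether, we use at most $10+12(q-1)\leq10+12e\sqrt{288g}\leq10+554\sqrt g$ queues.
\end{proof}

\section{Proof of Theorem~\ref{Track}: Track Layouts}\label{SecTrack}

A \emph{track layout} of $G$ is a partition of $V(G)$ into linearly ordered independent sets, called \emph{tracks}, with the following property: if $uv$ and $u'v'$ are edges, with $u\prec u'$ in one track and with $v$ and $v'$ together in another track, then $v\preceq v'$. The \emph{track-number} is the least number of tracks in such a layout. We wrap the layout of Section~\ref{SecPlanar} modulo $3$, which is a standard device~\cite{DPW04}.

\begin{proof}[Proof of Theorem~\ref{Track}]
Apply the construction in the proof of Theorem~\ref{Layered} to a BFS layering. Give each frame one of six \emph{labels}. A frame of index $y\geq1$ has label $(1,\,y\bmod3)$. A frame of index $0$ has label $(0,\,p\bmod3)$, where $p$ is the index of the parent of its chain, and $p=0$ for initial frames. The label of a frame determines its index modulo $3$.

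Put two vertices in the same track if they agree in their layer modulo $3$, in their parity, and in the generation modulo $3$ and the label of the frames whose combs contain them. Order each track by $\preceq$. There are at most $3\cdot2\cdot3\cdot6=108$ tracks.

Along an edge, the layer and the generation each change by at most $1$. If the generation does not change, then the index changes by at most $1$. So an edge within a track would be an intra-layer edge of type A. But the ends of such an edge have different parities, by (O1). Hence the tracks are independent sets.

Now fix two tracks. They determine the changes in layer and in generation along any edge between them. We claim that they also determine its type. If the generation does not change, then the indices modulo $3$ distinguish type A from type B. Otherwise, the tail is the end of smaller generation; let $y$ be the index of its frame. If the head has positive index, then the type is C. If the head has label $(0,\,p\bmod 3)$, then $p=y$ for type C and $p=y-1$ for type D. This proves the claim.

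Unless the edges between the two tracks are intra-layer edges of type A, the tracks also determine which end is the tail, and the parity of the tail. These edges then lie in one monotone class, with all their tails in one track, and the required property follows.

Finally, let $uv$ and $u'v'$ be intra-layer edges of type A, with $u\prec u'$ in one track. If $u$ and $u'$ are in different layers or different combs, then $v\prec v'$. Otherwise $u$ and $u'$ are not consecutive, since they have the same parity. Then $v\preceq v'$ by (O1).
\end{proof}

\section{Open Problems}\label{SecOpen}

\begin{enumerate}
\item The maximum queue-number of a planar graph is now known to lie between $4$ and $10$. Is there a planar graph that needs five queues? For the upper bound, a natural target is type C, the only type for which we use more than two queues.

\item Is the maximum queue-number of a bipartite planar graph $3$, $4$ or $5$?

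\item By Theorem~\ref{Genus}, the maximum queue-number of a graph of Euler genus $g$ is $\Theta(\sqrt g)$. Are complete graphs asymptotically extremal?

\item Combs rely on the cyclic order of the edges in a planar cut. Is there a substitute that gives good bounds for graphs excluding a fixed minor?
\end{enumerate}

\end{document}
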